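\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\EX}{\mathbb{E}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{Multipoint Passage Probabilities of SLE${}_{8/3}$\\ and Brownian Loops}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract:}\quad
We compute, for every $n$, the probability that chordal SLE${}_{8/3}$ passes
on prescribed sides of $n$ given points. The cases known before were $n=1$
and $n=2$. The answer is built from an $n$-fold integral that solves null
field equations for both $\kappa$ and $16/\kappa$. It gives a bounded
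martingale, whose final value is found with the Virasoro algebra. The
$\kappa$-derivative of the same integral gives the mass of Brownian loops
that surround any prescribed set of two or more of the points.

\section{Introduction}

For $\kappa\le4$ a chordal Schramm-Loewner Evolution (SLE) is a simple curve
that cuts its domain in two. A direct way to describe such a curve is to
mark $n$ points and ask on which side each of them falls. These passage
probabilities are the finite dimensional distributions of the random region
to the right of the curve, and they determine all moments of its area. The
value $\kappa=8/3$ is of particular interest, since it describes the outer
boundary of planar Brownian motion and, conjecturally, the self-avoiding
walk.

Schramm \cite{S} solved the problem for one point, where it reduces to an
ordinary differential equation. With two points one already faces a partial
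differential equation in three variables. Simmons and Cardy \cite{SC}
predicted its solution at $\kappa=8/3$, by representing the points as twist
operators with a vanishing descendant at level two. Their formula was proved
by Beliaev and Johansson Viklund \cite{BJV}. As far as we know, no formula
has been proved for three or more points.

There is a parallel question for loops: what is the mass of the Brownian
loops whose outer boundary surrounds certain marked points and no others?
These masses determine the correlation functions of the layering operators
of the Brownian loop soup \cite{CGK}. Gamsa and Cardy \cite{GC} predicted
them for two points in a simply connected domain and for four points on the
sphere. Han, Wang and Zinsmeister \cite{HWZ} proved the two point formula,
and the corresponding correlation functions are worked out in \cite{CFGK}.
The recent results of \cite{JSW} on conformal loop ensembles in the disk
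also concern two points.

We solve the passage problem, and the loop problem in simply connected
domains, for any number of points. The method comes from the approach of
Kyt\"ol\"a and Kemppainen \cite{KK} to reversibility and duality. They use a
partition function that satisfies null field equations for $\kappa$ and for
$16/\kappa$ at different points. They then use the Virasoro structure of its
local martingales to see what survives when points fuse, and compare initial
and final values. Here we put the dual equation at points of the bulk. This
leads to a local martingale that is a polynomial in the position of the tip,
up to an elementary factor. Only the leading coefficient of the polynomial
survives at the final time, and the Virasoro algebra forces this coefficient
to be constant when the central charge vanishes.

Several other ingredients are borrowed. The dual equations at the bulk
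points are the ones proposed in \cite{GC,SC}. Integral solutions of null
field equations go back to Dotsenko and Fateev \cite{DF}, and in the SLE
context to Dub\'edat \cite{D}. The cancellation \eqref{eq:cancel} below is a
simple case of the quantum group symmetry of such integrals, see \cite{KP}.
Verification by a bounded martingale is the strategy of \cite{S,BJV}.
Counting single loops by a derivative at central charge zero is the idea of
\cite{GC}, and the relation of bubbles to Virasoro generators appears in
\cite{FW}. The main results are Theorems \ref{thm:pass} and \ref{thm:loop}
and Corollary \ref{cor:all}.

\section{Schramm-Loewner Evolutions}\label{sec:sle}

We work in the upper half plane $\bH$. Chordal SLE${}_\kappa$ from
$x\in\bR$ to $\infty$ is defined by
\[
\frac{\ud}{\ud t}g_t(z)=\frac{2}{g_t(z)-X_t},\qquad g_0(z)=z,\qquad
X_t=x+\sqrt\kappa\,B_t .
\]
For $\kappa\le4$ the trace is a simple curve tending to $\infty$, and it
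almost surely misses any given point $z\in\bH$ \cite{RS}. Put $s(z)=1$ if
$z$ lies to the right of the trace and $s(z)=-1$ if it lies to the left.
Schramm \cite{S} showed that almost surely
\begin{equation}\label{eq:schramm}
\frac{\Re\,g_t(z)-X_t}{\Im\,g_t(z)}\longrightarrow s(z)\cdot\infty
\qquad\text{as }t\to\infty .
\end{equation}

We also need the partition functions of product form \cite{K,KK}. Given
points $\zeta_a$ with charges $\rho_a$, let
\begin{equation}\label{eq:product}
\Phi=\prod_{a<b}(\zeta_a-\zeta_b)^{\rho_a\rho_b/2\kappa},\qquad
\delta_a=\frac{\rho_a(\rho_a+4-\kappa)}{4\kappa} .
\end{equation}
If $\rho_a=2$, a partial fraction expansion shows that $\Phi$ is
annihilated by the null field operator
\[
\sD^{(\zeta_a)}_\kappa=\frac\kappa2\,\partial_{\zeta_a}^2+\sum_{b\ne a}
\Big(\frac{2}{\zeta_b-\zeta_a}\,\partial_{\zeta_b}
-\frac{2\delta_b}{(\zeta_b-\zeta_a)^2}\Big).
\]
The substitution $\kappa\mapsto16/\kappa$, $\rho\mapsto-4\rho/\kappa$
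changes neither the exponents nor the weights in \eqref{eq:product}. So if
$\rho_a=-\kappa/2$, then $\Phi$ is annihilated by
$\sD^{(\zeta_a)}_{16/\kappa}$. A point with this charge has the weight
\[
h=\frac{3\kappa-8}{16},
\]
which vanishes at $\kappa=8/3$. A point with charge $\kappa$ has weight $1$.

\section{The partition function $Z$ of $n$ bulk points}\label{sec:Z}

Let $0<\kappa<4$ and $\alpha=\kappa/4$. A configuration
$z=(z_1,\ldots,z_n)$ consists of distinct points $z_j=r_j+iy_j$ of $\bH$.
We call it generic if the real parts $r_j$ are distinct. Let $I_j$ be the
vertical segment from $\bar z_j$ to $z_j$, with the parametrization
\[
u_j=r_j+iy_jt_j,\qquad -1<t_j<1 .
\]
Let $\beta(\ud t)$ be the probability measure on $(-1,1)$ proportional to
$(1-t^2)^{-\alpha}\ud t$. For $r_j>r_k$ set
\begin{equation}\label{eq:Lambda}
\Lambda_{jk}=\Lambda_{kj}=
\frac{(u_j-u_k)^{2\alpha}\;|z_j-z_k|^\alpha\,|z_j-\bar z_k|^\alpha}
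{(u_j-z_k)^\alpha(u_j-\bar z_k)^\alpha(z_j-u_k)^\alpha(\bar z_j-u_k)^\alpha}.
\end{equation}
All the differences have positive real part, and we take principal powers.
For generic $z$ write
\[
\langle f\rangle=\int_{(-1,1)^n}f\;\prod_{j<k}\Lambda_{jk}\;
\beta(\ud t_1)\cdots\beta(\ud t_n)
\]
and define, for $x\in\bR$,
\begin{equation}\label{eq:def}
S(x;z)=\Big\langle\prod_{j=1}^n\frac{u_j-x}{|z_j-x|}\Big\rangle,\qquad
F(z)=\langle1\rangle,\qquad Z=S\prod_{j=1}^ny_j^{-2h}.
\end{equation}
These functions are real, since changing the signs of all $t_j$ conjugates
the integrands. They are invariant under translations, and $S$ and $F$ are
invariant under dilations.

\paragraph{Null field equations.}
Give charge $2$ to $x$, charge $-\kappa/2$ to each of the $2n$ points
$w\in\{z_j,\bar z_j\}$, and charge $\kappa$ to each $u_j$. Near a generic
configuration, $Z$ is a constant multiple of
$\int\Phi\,\ud u_1\cdots\ud u_n$ over $I_1\times\cdots\times I_n$. Indeed,
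$\Lambda_{jk}$ collects the factors of $\Phi$ that couple the indices $j$
and $k$, while
$(z_j-\bar z_j)^{\alpha/2}(u_j-z_j)^{-\alpha}(u_j-\bar z_j)^{-\alpha}\ud u_j$
is proportional to $y_j^{-2h}\beta(\ud t_j)$.

Because $u_j$ has weight $1$, its term in the null field operator at a point
$\zeta$ is the total derivative
$\partial_{u_j}\big(2\Phi/(u_j-\zeta)\big)$. Suppose for a moment that
$\alpha<-3$. Then $\Phi$ vanishes to order greater than three at the ends of
the segments. We may therefore differentiate under the integral, and the
total derivatives integrate to zero. This gives
\begin{equation}\label{eq:null}
\sD^{(x)}_\kappa Z=0,\qquad \sD^{(w)}_{16/\kappa}Z=0
\quad\text{for all }w\in\{z_j,\bar z_j\},
\end{equation}
where the operators now involve only $x$ and the $2n$ points $w$. In the
variables $t_j$ one sees that $Z$ and its derivatives are analytic in
$\alpha<1$. Hence \eqref{eq:null} holds for $0<\alpha<1$ too.

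The dual equations are the reason for the choice of charges. In what follows
we only use the equation at $x$, which in terms of $S$ reads
\begin{equation}\label{eq:pde}
\Big(\frac\kappa2\,\partial_x^2+\sV_x+\frac{3\kappa-8}{2}
\sum_j\frac{y_j^2}{|z_j-x|^4}\Big)S=0,\qquad
\sV_x=\sum_w\frac{2}{w-x}\,\partial_w .
\end{equation}

\paragraph{A cancellation.}
Using principal branches, put
\begin{align*}
\omega_k(v,u)&=\exp\Big(\alpha\Log\frac{v-u}{v-z_k}
+\alpha\Log\frac{v-u}{v-\bar z_k}\Big),\\
W_j(v)&=\big((v-z_j)(v-\bar z_j)\big)^{-\alpha}.
\end{align*}
The first function is holomorphic as long as $v$ is off the segments from
$u$ to $z_k$ and from $u$ to $\bar z_k$. The second is holomorphic off the
two rays $\{r_j+i\tau:|\tau|\ge y_j\}$. For either order of $r_j$ and $r_k$,
\begin{equation}\label{eq:split}
\Lambda_{jk}=\omega_k(u_j,u_k)\,W_j(u_k)\,
|z_j-z_k|^\alpha|z_j-\bar z_k|^\alpha .
\end{equation}
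We claim that for any $G$ holomorphic near $I_k$,
\begin{equation}\label{eq:cancel}
\int\beta(\ud t_k)\oint\omega_k(v,u_k)\,G(v)\,G(u_k)\,\ud v=0,
\end{equation}
where $v$ runs over a small loop around $I_k$. To see this, shrink the loop
onto $I_k$. At $v=r_k+iy_k\tau$ the boundary values of $\omega_k(v,u_k)$
from the right and from the left are
\[
e^{\pm i\pi\alpha\sgn(\tau-t_k)}\,|\tau-t_k|^{2\alpha}(1-\tau^2)^{-\alpha}.
\]
Their difference, multiplied by $(1-t_k^2)^{-\alpha}G(v)G(u_k)$, is
integrable and antisymmetric in $(\tau,t_k)$. Its integral is zero.

\paragraph{Segments can pass through each other.}
The Loewner flow does not preserve genericity, so we must continue $S$ to
all configurations. Fix any configuration $z^0$, labelled so that
$y^0_1\le\cdots\le y^0_n$. Call a maximal set of its points with the same
real part a column. Let $T_j$ be the closed triangle with base $I_j$ and
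apex $r_j+\lambda y_j$, and let $\Gamma_j$ be the path from $\bar z_j$ to
$z_j$ through the apex. Choose $\lambda>0$ so small that triangles from
different columns have disjoint projections to $\bR$. Then for $z$ near
$z^0$ and $k<j$, the triangle $T_k$ meets neither $\Gamma_j$ nor the two
rays of $W_j$.

Let $z$ be generic and near $z^0$. Write each $\Lambda_{jk}$, $k<j$, in the
form \eqref{eq:split}, and write $\beta(\ud t_j)$ as a constant times
$y_j^{2\alpha-1}W_j(u_j)\,\ud u_j$. We replace $I_j$ by $\Gamma_j$ for
$j=n,n-1,\ldots,1$ in turn. At step $j$ the integrand is holomorphic in
$u_j$ inside $T_j$, except on the segments $I_k$ with $k<j$. Each of these
lies either in the interior of $T_j$ or outside $T_j$. The singularities at
$z_j$ and $\bar z_j$ are integrable. By Cauchy's theorem, the replacement
changes the integral by a sum of terms in which $u_j$ runs over a small loop
around one such $I_k$.

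In such a term, fix all variables other than $u_j$ and $u_k$, and set aside
the factor $\omega_k(u_j,u_k)\beta(\ud t_k)$. What remains is a function of
$u_j$ times a function of $u_k$. Up to constant factors, both are branches
near $I_k$ of
\[
G(v)=(v-x)\prod_{m\ne k}\big((v-z_m)(v-\bar z_m)\big)^{-\alpha}
\prod_{m\ne j,k}(v-u_m)^{2\alpha}.
\]
Two branches differ by a constant factor, so the term vanishes by
\eqref{eq:cancel}.

We arrive at an integral over $\Gamma_1\times\cdots\times\Gamma_n$ whose
form does not depend on the order of the real parts within the columns. It
is a real analytic function of $(\alpha,x,z)$ for all $z$ near $z^0$. Thus
$S$ extends analytically to all configurations. So does $F$, which is the
coefficient of $(-x)^n$ in the polynomial $S\prod_j|z_j-x|$.

\paragraph{A uniform bound.}
For $0<\delta<1$, call $z$ $\delta$-separated if
$|z_j-z_k|\ge\delta|z_j-\bar z_k|$ for all $j\ne k$. We show that for
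generic $\delta$-separated configurations
\begin{equation}\label{eq:L1}
\int\prod_{j<k}|\Lambda_{jk}|\;\beta(\ud t_1)\cdots\beta(\ud t_n)
\le C(n,\delta,\alpha).
\end{equation}
Label the points by increasing height, let $k<j$, and use \eqref{eq:split}.
Both $|u_k-z_j|$ and $|u_k-\bar z_j|$ are at least $|z_j-z_k|$. The larger
of them is at least $|z_j-r_k|\ge\frac12|z_j-\bar z_k|$. So the factors
after $\omega_k$ in \eqref{eq:split} have a product of modulus at most $2$.
Next let $v_j=r_j+iy_j|t_j|$. The distances from $u_j$ to the ends of $I_k$
are $|v_j-z_k|$ and $|v_j-\bar z_k|$, and
$|u_j-u_k|\le|v_j-\bar z_k|\le|v_j-z_k|+2y_k$. Hence
\[
|\Lambda_{jk}|\le2\Big(1+\frac{2y_k}{|v_j-z_k|}\Big)^\alpha .
\]
The right side depends on $t_j$ only, so it is enough to bound the
$\beta(\ud t_j)$-integral of its product over $k<j$.

The open disks $D_k$ with center $z_k$ and radius $\delta y_k$ are disjoint,
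because $|z_j-\bar z_k|\ge y_j+y_k$. The $k$th factor is at most
$2(1+2/\delta)$ unless $v_j\in D_k$, and this happens for at most one $k$ at
a time. When it happens we have $v_j\notin D_j$. Then $1-|t_j|\ge\delta$,
and the density of $\beta$ is bounded. The exceptional factor therefore
contributes at most a constant times
\[
\int_{|y_jt-y_k|\le y_k}\Big(\frac{3y_k}{|y_jt-y_k|}\Big)^\alpha\ud t
=\frac{2\cdot3^\alpha}{1-\alpha}\,\frac{y_k}{y_j}\le\frac{6}{1-\alpha}.
\]
This proves \eqref{eq:L1}.

Finally, $(u_j-x)/|z_j-x|$ has modulus at most $1$, and it differs from
$\sgn(r_j-x)$ by at most $2y_j/|z_j-x|$. Inserting this in \eqref{eq:def}
gives the estimates in the next theorem for generic configurations. They
extend to the other configurations by continuity, as do the equations
\eqref{eq:null}.

\begin{thm}\label{thm:Z}
For $0<\kappa<4$ the functions $S$ and $F$ extend real analytically to all
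configurations, and \eqref{eq:null} and \eqref{eq:pde} hold there. If $z$ is
$\delta$-separated, then $|S(x;z)|\le C$, and for
$x\notin\{r_1,\ldots,r_n\}$
\begin{equation}\label{eq:fusion}
\Big|S(x;z)-F(z)\prod_j\sgn(r_j-x)\Big|\le C\sum_j\frac{y_j}{|z_j-x|},
\end{equation}
where $C$ depends only on $n$, $\delta$ and $\kappa$.
\end{thm}

\section{The Virasoro action on the leading coefficient $F$}

By \eqref{eq:fusion}, all that remains of $S$ when each $z_j$ fuses with its
mirror image is a sign and the function $F$. To find $F$ we use the vector
fields
\[
\ell_m=\sum_ww^{m+1}\partial_w\quad(m\ge-1),\qquad
[\ell_m,\ell_k]=(k-m)\,\ell_{m+k},
\]
which represent one half of the Virasoro algebra. For $x<-\max_j|z_j|$ there
are convergent expansions
\[
S=F+\frac{F_1}{x}+\frac{F_2}{x^2}+\cdots,\qquad
\sV_x=-2\sum_{m\ge-1}x^{-m-2}\,\ell_m .
\]
Translation and dilation invariance of $S$ give
\[
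\ell_{-1}F=\ell_0F=0,\qquad \ell_{-1}F_m=(m-1)F_{m-1},\qquad
\ell_0F_m=mF_m .
\]

We first show that $F_1=0$, and it suffices to do so for generic $z$. From
\eqref{eq:def}, $F_1=\langle\sum_k(r_k-u_k)\rangle$. The function
$\Omega(v)=\prod_k\omega_k(v,u_k)$ is holomorphic off the segments, and at
infinity
\[
\Omega(v)=1+\frac{2\alpha}{v}\sum_k(r_k-u_k)+O(v^{-2}).
\]
Hence $4\pi i\alpha F_1=\sum_k\langle\oint_k\Omega(v)\,\ud v\rangle$, where
the $k$th loop surrounds $I_k$. By \eqref{eq:split}, the product of the
$\Lambda$'s depends on $u_k$ only through the factor $G(u_k)$, where
$G(v)=\prod_{m\ne k}\omega_m(v,u_m)$. Also
$\Omega(v)=\omega_k(v,u_k)G(v)$. So each term vanishes by \eqref{eq:cancel}.

Now read off the coefficients of $x^{-3}$ and $x^{-4}$ in \eqref{eq:pde}:
\begin{align*}
\kappa F_1-2(\ell_{-1}F_2+\ell_0F_1+\ell_1F)&=0,\\
3\kappa F_2-2(\ell_{-1}F_3+\ell_0F_2+\ell_1F_1+\ell_2F)
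+\tfrac{3\kappa-8}{2}\,F\sum_jy_j^2&=0 .
\end{align*}
With the relations above these become
\begin{equation}\label{eq:vir}
\ell_1F=0,\qquad
\ell_2F=\frac{3\kappa-8}{2}\Big(F_2+\frac F2\sum_jy_j^2\Big).
\end{equation}
In particular $F$ is killed by $\ell_{-1},\ell_0,\ell_1$, so it is M\"obius
invariant for every $\kappa$.

The factor $3\kappa-8$ in \eqref{eq:vir} is the one that occurs in the
central charge $c=(3\kappa-8)(6-\kappa)/2\kappa$. At $\kappa=8/3$ we get
$\ell_2F=0$, and repeated commutators with $\ell_1$ give $\ell_mF=0$ for all
$m\ge-1$. The $2n$ points $w$ are distinct, so by the Vandermonde
determinant the fields $\ell_{-1},\ldots,\ell_{2n-2}$ span the tangent
space. The space of configurations is connected, and therefore $F$ is
constant. To find the constant, keep the heights fixed and move the points
far apart horizontally. Then all $\Lambda_{jk}$ tend to $1$ uniformly.

\begin{thm}\label{thm:F}
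For $0<\kappa<4$ the function $F$ is invariant under the M\"obius
transformations of $\bH$, the coefficient $F_1$ vanishes, and \eqref{eq:vir}
holds. At $\kappa=8/3$ one has $F\equiv1$.
\end{thm}

\section{Setup for Passage Probabilities}

From now on $\kappa=8/3$ and $\alpha=2/3$, so that $h=0$ and $Z=S$.

It is instructive to look at the two known cases first. Write
$\theta_j=\arg(z_j-x)$. For $n=1$ there is no factor $\Lambda$, and the
symmetry of $\beta$ gives $S=\cos\theta_1$. This is Schramm's formula. For
$n=2$, Theorem \ref{thm:F} fixes the two top coefficients of the quadratic
polynomial $\langle(u_1-x)(u_2-x)\rangle$, so
\[
S=\cos\theta_1\cos\theta_2+H(z_1,z_2)\sin\theta_1\sin\theta_2
\]
with $H$ independent of $x$. This is the form of the result of
\cite{SC,BJV}, in which
$H=1-\sigma\,{}_2F_1(1,\frac43;\frac53;1-\sigma)$ and
$\sigma=|z_1-z_2|^2/|z_1-\bar z_2|^2$.

For general $n$ consider the process
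\[
M_t=S\big(X_t;g_t(z_1),\ldots,g_t(z_n)\big).
\]
It is defined for all $t\ge0$, since the trace misses the marked points. By
Theorem \ref{thm:Z} the function $S$ is smooth and satisfies
$(\frac\kappa2\partial_x^2+\sV_x)S=0$. It\^o's formula shows that $M$ is a
local martingale.

The initial configuration is $\delta$-separated for some $\delta>0$. The
Schwarz-Pick lemma, applied to $g_t^{-1}:\bH\to\bH$, shows that the
configuration stays $\delta$-separated with the same $\delta$ at all times.
So $M$ is a bounded martingale.

By \eqref{eq:schramm}, the ratio $\Im\,g_t(z_j)/|g_t(z_j)-X_t|$ tends to
zero, and the sign of $\Re\,g_t(z_j)-X_t$ is eventually $s(z_j)$. The
estimate \eqref{eq:fusion} together with $F\equiv1$ gives
\[
\lim_{t\to\infty}M_t=s(z_1)\cdots s(z_n)\qquad\text{almost surely.}
\]
Equating the expected initial and final values proves the following.

\begin{thm}\label{thm:pass}
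For SLE${}_{8/3}$ from $x$ to $\infty$ in $\bH$ and points
$z_j=r_j+iy_j\in\bH$ with distinct real parts,
\[
\EX\Big[\prod_{j=1}^ns(z_j)\Big]
=\frac{1}{B(\frac12,\frac13)^n}\int_{(-1,1)^n}
\prod_{j=1}^n\frac{r_j-x+iy_jt_j}{|z_j-x|}\;\prod_{j<k}\Lambda_{jk}\;
\prod_{j=1}^n\frac{\ud t_j}{(1-t_j^2)^{2/3}} ,
\]
where $\Lambda_{jk}$ is given by \eqref{eq:Lambda} with $\alpha=2/3$ and $B$
is Euler's beta function. For arbitrary distinct points the expected value
is the analytic extension $S(x;z)$ of this integral. It satisfies the
$\kappa=6$ null field equation at each $z_j$ and each $\bar z_j$.
\end{thm}

\section{Setup for Brownian Loops}

Let $\mu$ be the Brownian loop measure in $\bH$ and $\nu$ the Brownian
bubble measure rooted at $0$, normalized as in \cite{LW}. The filling $K$ of
a loop or bubble is the complement of the unbounded component of its
complement. We say that $z$ is surrounded if $z\in K$. In this section
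$s(z)=-1$ for surrounded points and $s(z)=1$ for the others. Small loops
have infinite mass, so we subtract the one point terms and set
\[
Q(z)=\prod_js(z_j)-1-\sum_j\big(s(z_j)-1\big),\qquad
A(z)=\int Q(z)\,\ud\mu .
\]
The function $Q$ vanishes unless at least two points are surrounded.

We use three known facts.
\begin{itemize}
\item[(a)] The loop measure is conformally invariant and has the restriction
property. If $g_t$ is the Loewner flow with constant driving function $0$,
then the restriction of $\mu$ to loops that hit the slit grown up to time
$T$ is $2\int_0^T(g_t^{-1})_*\nu\,\ud t$ \cite{LW}.
\item[(b)] Let $D\subset\bH$ be simply connected and contain a half disk
around $0$, and let $\varphi:D\to\bH$ be conformal with $\varphi(0)=0$. The
$\nu$-mass of bubbles that leave $D$ is $-\frac16$ times the Schwarzian
derivative of $\varphi$ at $0$. For small $\eps>0$, SLE${}_{8/3}$ from
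$\eps$ to $0$ stays in $D$ with probability
$\big(\eps^2\varphi'(0)\varphi'(\eps)/\varphi(\eps)^2\big)^{5/8}$
\cite{LSW,LW}.
\item[(c)] One has $\nu[z\in K]=\frac25(\Im\,z)^2/|z|^4$. The $\mu$-mass of
loops that surround $z$ and leave a simply connected subdomain $D\ni z$ is
$\frac15$ times the logarithm of the ratio of the conformal radii of $\bH$
and $D$ at $z$ \cite{GT,W}.
\end{itemize}
By (c), $A$ is finite, and it tends to zero when the points move far apart
horizontally at fixed heights. By (a), it is M\"obius invariant.

\paragraph{From curves to bubbles.}
Let $K$ also denote the closed region between $[0,\eps]$ and an
SLE${}_{8/3}$ from $\eps$ to $0$. Let $\nu_\eps$ be $\frac85\eps^{-2}$ times
its law. We need that, for every nonempty set $J$ of indices,
\begin{equation}\label{eq:bubble}
\lim_{\eps\to0}\nu_\eps[z_j\in K\text{ for all }j\in J]
=\nu[z_j\in K\text{ for all }j\in J].
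\end{equation}
For a single point this follows from $S=\cos\theta_1$ and (c).

In general, a Taylor expansion in (b) shows that the $\nu_\eps$-mass of the
event of leaving $D$ converges to its $\nu$-mass. Staying in both $D$ and
$D'$ means staying in the component of $D\cap D'$ adjacent to $0$. By
inclusion and exclusion, the masses of finite intersections of leaving
events converge as well.

For each $j$, enumerate the polygonal slits from $z_j$ to
$\bR\setminus\{0\}$ whose vertices other than $z_j$ are rational. Let
$E_{j,N}$ be the event that $K$ meets the first $N$ of them. It is a finite
intersection of leaving events and it contains $\{z_j\in K\}$. For bubbles
it decreases to $\{z_j\in K\}$ as $N\to\infty$. With the one point case this
gives
\[
\lim_{\eps\to0}\nu_\eps\big[E_{j,N}\setminus\{z_j\in K\}\big]
=\nu\big[E_{j,N}\setminus\{z_j\in K\}\big]
\longrightarrow0\quad\text{as }N\to\infty .
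\]
So we may replace $\{z_j\in K\}$ by $E_{j,N}$ on both sides of
\eqref{eq:bubble} with an arbitrarily small error, and \eqref{eq:bubble}
follows.

\paragraph{The derivative in $\kappa$.}
Let $x\to-\infty$ and put $\eps=-1/x$. The inversion $\iota(v)=-1/v$ takes
the SLE from $x$ to $\infty$ to the SLE from $\eps$ to $0$, and it takes the
left side of the trace to $K$. Since $S=1+F_2\,\eps^2+O(\eps^3)$, Theorem
\ref{thm:pass} and \eqref{eq:bubble} give
\[
F_2(z)=\frac58\int\Big(\prod_js(\iota z_j)-1\Big)\ud\nu .
\]
For one point the left side is $-y_1^2/2$. Now let $\dot F$ be the
derivative of $F$ with respect to $\alpha$ at $\alpha=2/3$. We have
$3\kappa-8=12\alpha-8$, so differentiating \eqref{eq:vir} yields
\[
\ell_2\dot F(z)=6\Big(F_2+\frac12\sum_jy_j^2\Big)
=\frac{15}{4}\int Q(\iota z)\,\ud\nu .
\]
The function $\dot F$ is M\"obius invariant by Theorem \ref{thm:F}, and
$\iota$ takes the vector field $\sV_0$ to $-2\ell_2$. Therefore
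\[
\sV_0\dot F(z)=-\frac{15}{2}\int Q(z)\,\ud\nu .
\]
On the other hand, for small $T$ the decomposition (a) gives
\[
A(g_Tz)-A(z)=-2\int_0^T\!\!\int Q(g_tz)\,\ud\nu\,\ud t .
\]
Thus $U=A-\frac4{15}\dot F$ is constant along the flow of $\sV_0$. By
translation invariance it is constant along the flow of every $\sV_x$.

These vector fields span the tangent space, because
$\sum_wc_w/(w-x)$ vanishes for all $x$ only if all $c_w$ vanish. Composing
the flows of $2n$ of them, we reach a whole neighborhood of any
configuration. So $U$ is constant. When the points move far apart
horizontally, $\log\Lambda_{jk}\to0$ uniformly. Then $\dot F\to0$ as well as
$A\to0$, and hence $U=0$.

\begin{thm}\label{thm:loop}
For all distinct $z_1,\ldots,z_n\in\bH$,
\[
\int\Big(\prod_js(z_j)-1-\sum_j\big(s(z_j)-1\big)\Big)\ud\mu
=\frac4{15}\,\dot F(z).
\]
For generic configurations, with $\alpha=2/3$ and
$b=\int\log(1-t^2)\,\beta(\ud t)$,
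\[
\dot F(z)=\Big\langle\frac32\sum_{j<k}\log\Lambda_{jk}
-\sum_j\big(\log(1-t_j^2)-b\big)\Big\rangle ,
\]
where $\log\Lambda_{jk}$ is formed from the principal logarithms of the
factors in \eqref{eq:Lambda}.
\end{thm}

\section{Enough signs to find all probabilities}

Theorems \ref{thm:pass} and \ref{thm:loop} concern products of signs, and
these products span all functions of the signs. For
$J\subset\{1,\ldots,n\}$ let $z_J$ be the configuration of the points with
indices in $J$, and set $S(x;z_\emptyset)=1$. The indicator of the event
that $s(z_j)=-1$ exactly for $j\in L$ is
\[
2^{-n}\sum_J(-1)^{|L\cap J|}\prod_{j\in J}s(z_j).
\]
For the curve we simply take expected values. For loops suppose that
$|L|\ge2$. Then the sum of $(-1)^{|L\cap J|}$ vanishes both over all $J$ and
over all $J$ containing a given index. We may therefore replace each product
by $Q(z_J)$ and integrate.

\begin{cor}\label{cor:all}
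Let $z_1,\ldots,z_n\in\bH$ be distinct and let $L\subset\{1,\ldots,n\}$. The
probability that the points to the left of the SLE${}_{8/3}$ trace from $x$
to $\infty$ are exactly those with indices in $L$ is
\[
2^{-n}\sum_J(-1)^{|L\cap J|}\,S(x;z_J).
\]
If $|L|\ge2$, the mass of the Brownian loops in $\bH$ that surround exactly
the points with indices in $L$ is
\[
\frac{4}{15}\,2^{-n}\sum_{|J|\ge2}(-1)^{|L\cap J|}\,\dot F(z_J).
\]
\end{cor}

Both statements carry over to any simply connected proper subdomain of the
plane by conformal invariance. In a Brownian loop soup, the numbers of loops
that surround exactly the various sets $L$ are independent Poisson
variables, with means proportional to these masses. Together with the one
point formula in (c), the corollary therefore gives all $n$-point functions
of the layering operators of \cite{CGK} in such a domain.

\section{Conclusions}

One family of integrals gives all passage probabilities of SLE${}_{8/3}$,
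and its derivative in $\kappa$ gives the corresponding masses of Brownian
loops. The dual null field equations select the integrals, and the relation
\eqref{eq:vir} does the rest. Its value at central charge zero identifies
the final value of the martingale, and its derivative there identifies the
bubble measure.

The results are specific to $\kappa=8/3$. For other $\kappa<4$ the function
$Z$ still defines a local martingale, but $h$ is no longer zero. The
martingale then carries powers of conformal radii along with the factor $F$,
so it does not compute unweighted passage probabilities. Finding those for
two or more points is a problem that we leave open.

\end{document}
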